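\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\def\cW{{\mathcal W}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cC{{\mathcal C}}
\def\cU{{\mathcal U}}
\def\cO{{\mathcal O}}
\def\ga{{\mathfrak a}}
\def\gp{{\mathfrak p}}
\def\gsl{{\mathfrak{sl}}}
\def\ggl{{\mathfrak{gl}}}
\def\one{{\bf 1}}
\def\bC{{\mathbb C}}
\def\bZ{{\mathbb Z}}

\title{Unitary quotients of the universal $\cW_{\infty}$-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\pagestyle{plain}

\noindent ABSTRACT. The $2$-parameter vertex algebra $\cW(c,\lambda)$ of type $\cW(2,3,4,\dots)$ has among its quotients the principal $\cW$-algebras of type $A$ and the Gaiotto--Rap\v{c}\'ak $Y$-algebras. We determine every point $(c,\lambda)$ at which its simple quotient is unitary, which is the analogue for $\cW_{\infty}$ of the Friedan--Qiu--Shenker theorem. There are five families: the $\cW_N$-algebras with $c\geq N-1$, the unitary $\cW_N$ minimal models, a discrete series coming from the noncompact cosets $\mathrm{SU}(k,1)/\mathrm{U}(k)$ at integer levels $\ell\leq -2k-1$, the $\gsl_2$ parafermion algebras at real levels $\ell<-2$, and the $\mathrm{U}(k)$-orbifolds of $2k$ free bosons. We transfer the action of the affine Yangian from the principal truncation curves to the universal algebra, and use it to follow the Shapovalov form along a truncation curve through its intersections with the others.

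\section{Introduction}

The simple Virasoro vertex algebra is unitary exactly when $c\geq 1$ or $c=1-\frac{6}{m(m+1)}$ for an integer $m\geq 2$. Necessity is due to Friedan, Qiu, and Shenker \cite{FQS} (see also \cite{La}), and the discrete series was constructed by Goddard, Kent, and Olive \cite{GKO}. The next case to consider is a vertex algebra generated by a Virasoro field $L$ and a primary field $W$ of weight $3$. Under mild hypotheses, such an algebra is a quotient of Linshaw's universal algebra $\cW_{\infty}=\cW(c,\lambda)$ \cite{Lin}. The parameter plane contains infinitely many {\it truncation curves} along which $\cW(c,\lambda)$ is not simple. They carry the principal $\cW$-algebras $\cW^{\kappa}(\gsl_N)$ and, more generally, the $Y$-algebras \cite{GR,PR,CL}. The question of which points give unitary algebras arises in higher spin holography, where $\cW_{\infty}$ is the symmetry algebra \cite{GG}.

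The results on this question that we know of each concern particular curves. The two curves where the algebra becomes linear were treated in \cite{FKRW} and \cite{KL}. Unitarity of the $\mathrm{SL}_2(\mathbb R)/\mathrm U(1)$ coset goes back to \cite{DPL}, and its relation to $\cW_{\infty}$ to \cite{BK}. Arakawa, Creutzig, and Linshaw determined which $\cW_N$ minimal models are unitary \cite{ACL}. Carpi, Tanimoto, and Weiner proved that $\cW_3$ is unitary for $c\geq 2$ \cite{CTW}. Most recently, Kac, M\"oseneder Frajria, and Papi showed that principal $\cW$-algebras are unitary at infinitely many levels \cite{KMP}. Here we answer the question on the whole plane.

Our approach follows the one taken by Creutzig, Kovalchuk, and Linshaw in their work on $\cW^{\mathfrak{sp}_2}_{\infty}$ \cite{CKL}. They establish properties of a universal algebra by checking them on infinitely many of its quotients, and then draw conclusions at the points where two truncation curves meet. They do this for free generation, subalgebras, and rationality. We do it for positivity.

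\subsection{Main result}
Write $\cW_{c,\lambda}$ for the simple quotient of $\cW(c,\lambda)$. It is trivial when $c=0$. Set
\begin{equation}\label{eq:grass}
c(\ell,k)=\frac{k(\ell-1)(2\ell+k+1)}{(\ell+k)(\ell+k+1)},\qquad
\lambda(\ell,k)=\frac{(\ell+k)(\ell+k+1)}{(\ell-2)(\ell+2k)(3\ell+2k+2)}.
\end{equation}
For a positive integer $k$, this is the truncation curve of the coset
$$\cG^{\ell}(k)=\mathrm{Com}(V^{\ell}(\ggl_k),V^{\ell}(\gsl_{k+1})).$$

\begin{theorem}\label{thm:main}
Let $(c,\lambda)\in\bC^2$ with $c\neq 0$. Then $\cW_{c,\lambda}$ is unitary if and only if $(c,\lambda)$ belongs to one of the following families.
\begin{enumerate}
\item $c\geq N-1$ is real and $\lambda=\frac{N^2-1}{(N-2)(3N^2-N-2+c(N+2))}$, for an integer $N\geq 3$.
\item $(c(\ell,k),\lambda(\ell,k))$, for integers $k\geq 1$ and $\ell\geq 3$.
\item $(c(\ell,k),\lambda(\ell,k))$, for integers $k\geq 1$ and $\ell\leq -2k-1$.
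\item $(c(\ell,1),\lambda(\ell,1))$, for real $\ell<-2$.
\item $(2k,0)$, for an integer $k\geq 1$.
\end{enumerate}
\end{theorem}

Family (1) consists of principal $\cW$-algebras of $\gsl_N$, and (2) of the unitary minimal models of $\gsl_{\ell}$. Family (4) consists of parafermion algebras, and (5) of Heisenberg orbifolds. We make no claim of priority for the unitarity of these four. Family (3) meets (4) when $k=1$ or $\ell=-2k-1$. Its unitarity follows from the no-ghost argument of Frenkel, Garland, and Zuckerman \cite{FGZ}, which Bj\"ornsson and Hwang applied to noncompact cosets \cite{BH}. The main content of the theorem is that nothing else occurs.

One consequence is that the freely generated algebra $\cW(c,\lambda)$ is never unitary. Another concerns the higher spin parameter $\mu$ of \cite{GG}. The minimal models have large $c$ limits with $0\leq\mu\leq 1$. Every $\mu$ with $1<\mu<2$ is also such a limit of unitary algebras, and these must come from family (3); see Corollary \ref{cor:final}.

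The proof uses the affine Yangian of $\ggl_1$. Its action on $\cW_N$-modules is due to Schiffmann--Vasserot \cite{SV} and Maulik--Okounkov \cite{MO}. Its plane partition module was found in the trigonometric setting in \cite{FJMM}, and related to $\cW_{\infty}$ by Proch\'azka \cite{Pro}. The location of the zeros of the Shapovalov determinant was predicted from this picture \cite{Pro,PR}. The determinant does not suffice for us, because it vanishes identically on the curves where all the unitary points lie. We therefore prove a local splitting of the form itself (Theorem \ref{thm:local}), which holds also at points where the Yangian has no eigenbasis. With it, we can adapt the first intersection argument of \cite{FQS,La}.

\subsection{Organization}
Section \ref{sec:VOA} collects the facts we need about $\cW_{\infty}$ and unitarity. In Section \ref{sec:form} we describe the Shapovalov form near an intersection of truncation curves. In Section \ref{sec:families} we show that the five families are unitary, and in Section \ref{sec:complete} we exclude all other points.

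\section{Vertex algebras}\label{sec:VOA}

\subsection{The algebra $\cW_{\infty}$}
\begin{theorem}[\cite{Lin}]\label{thm:Lin}
There is a vertex algebra $\cW(c,\lambda)$, freely generated by $L$, $W=W^3$, and $W^{i+1}=W_{(1)}W^i$ for $i\geq 3$, with structure constants in $\mathbb Q[c,\lambda]$. Here $L$ is a conformal vector of central charge $c$, and $W$ is primary of weight $3$ with $W_{(5)}W=\frac c3\one$. There is an involution $\theta$ with $\theta L=L$ and $\theta W=-W$. If $c\neq 0,-2$, then $\cW_{c,\lambda}\cong\cW_{c,\lambda'}$ implies $\lambda=\lambda'$.
\end{theorem}

For $\lambda\neq 0$, there is a unique unordered triple $\mu_1,\mu_2,\mu_3$ with
\begin{equation}\label{eq:mu}
\mu_1\mu_2+\mu_1\mu_3+\mu_2\mu_3=0,\qquad c=\prod_i(\mu_i-1),\qquad \lambda^{-1}=\prod_i(\mu_i-2).
\end{equation}
These are the three values of the parameter $\mu$ of \cite{GG}. When they are nonzero we put $x_i=1/\mu_i$ and $\sigma=x_1x_2x_3$. Then $x=(x_1,x_2,x_3)$ lies in
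$$\cU=\{x\in\bC^3\ |\ x_1+x_2+x_3=0,\ \sigma\neq 0,\ x_i\neq\tfrac12\text{ for all }i\},$$
and
$$c=\frac{\prod_i(1-x_i)}{\sigma},\qquad \lambda=\frac{\sigma}{\prod_i(1-2x_i)}.$$
The points not reached from $\cU$ form two {\it exceptional curves}: the line $\lambda=0$, and the curve where the triple is $(0,0,c+1)$.

\subsection{Some $1$-parameter quotients}\label{sub:quot}
We use the following identifications from \cite[Sections 7 and 8]{Lin}.

Let $N\geq 3$. At a generic point of the line $x_3=1/N$, the algebra $\cW(c,\lambda)$ maps onto $\cW^{\kappa}(\gsl_N)$, where $\kappa+N=-x_1/x_2$. The map is bijective in weights at most $N$. On this line $\lambda$ is given by the formula in Theorem \ref{thm:main}(1), and
\begin{equation}\label{eq:cN}
c=(N-1)\Big(1+\frac{N+1}{Nx_1x_2}\Big).
\end{equation}
The point $c=N-1$ of this curve is the exceptional point with triple $(0,0,N)$. There the simple quotient is $\cW^{1-N}(\gsl_N)\cong L_1(\gsl_N)^{\mathrm{SL}_N}$, which is freely generated of type $\cW(2,\dots,N)$ and unitary \cite{FKRW}.

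For a positive integer $k$ and generic $\ell$, the coset $\cG^{\ell}(k)$ is a quotient of $\cW(c,\lambda)$ at the point \eqref{eq:grass}. This point corresponds to
\begin{equation}\label{eq:xgrass}
x=\frac1\ell\,(-\ell-k-1,\ 1,\ \ell+k).
\end{equation}
As $\ell\to\infty$, the point tends to $(2k,0)$, and the coset tends to the orbifold $\cH(2k)^{\mathrm{GL}_k}$ of the rank $2k$ Heisenberg algebra.

\subsection{Unitarity}
We use the definition of \cite{DL1,CKLW}. Twisting the invariant form of \cite{Li} by $\theta$ gives a symmetric bilinear form on $\cW(c,\lambda)$ with
$$\langle\one,\one\rangle=1,\qquad L_m^{\dagger}=L_{-m},\qquad W_m^{\dagger}=W_{-m}.$$
Its radical is the maximal ideal. Let $G_w$ be its Gram matrix in the PBW basis of weight $w$, and let $D_w=\det G_w\in\mathbb Q[c,\lambda]$. We say that a real symmetric matrix is {\it nonnegative} if it is positive semidefinite. Nonnegativity is a closed condition, and the signature is constant along any path on which the rank is constant.

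\begin{lemma}\label{lem:unit}
Let $c\neq 0$. Then $\cW_{c,\lambda}$ is unitary if and only if $c>0$, $\lambda$ is real, and every $G_w$ is nonnegative.
\end{lemma}

\begin{proof}
Suppose that $\cW_{c,\lambda}$ is unitary. The norm of $L$ gives $c>0$. The primary vectors of weight $3$ are the multiples of $W$, and $W_{(5)}W$ is real, so the PCT operator sends $W$ to $\pm W$. After composing with $\theta$ if necessary, we get an antilinear automorphism fixing $L$ and $W$. Hence $\lambda=\bar\lambda$ by Theorem \ref{thm:Lin}. The adjoint of $W_m$ is $\pm W_{-m}$, and the sign is $+$ because $W$ has positive norm. So the inner product is the Hermitian extension of $\langle\ ,\ \rangle$.

Conversely, if all $G_w$ are nonnegative, this Hermitian extension is positive definite on $\cW_{c,\lambda}$. The algebra is generated by the Hermitian quasi-primary fields $L$ and $W$, so it is unitary \cite[Section 5]{CKLW}.
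\end{proof}

\begin{lemma}\label{lem:small}
If $0<c<1$ and $\cW_{c,\lambda}$ is unitary, then $(c,\lambda)=(c(3,1),\lambda(3,1))$.
\end{lemma}

\begin{proof}
Dong and Lin classified the unitary vertex operator algebras with $c<1$ \cite{DL2}. The only one with a primary vector of weight $3$ is $L(\frac45,0)\oplus L(\frac45,3)$. This is the $\gsl_3$ minimal model, which is the simple quotient at the stated point. Now apply Theorem \ref{thm:Lin}.
\end{proof}

\begin{lemma}\label{lem:exc}
$D_w$ does not vanish identically on either exceptional curve.
\end{lemma}

\begin{proof}
By Subsection \ref{sub:quot}, $D_w\neq 0$ at the triple $(0,0,N)$ for $N\geq\max(w,3)$. For the line $\lambda=0$, consider $\cH(2k)^{\mathrm{GL}_k}$. By Weyl's fundamental theorems it is strongly generated by $U_a=\sum_i:\!\alpha^i\partial^a\bar\alpha^i\!:$ for $a\geq 0$, with no relations below weight $(k+1)(k+2)$. Wick's theorem gives $(U_1)_{(1)}U_a=(a+3)U_{a+1}-2\partial U_a$, so it is generated in weights $2$ and $3$. It is unitary, hence simple. Therefore $D_w(2k,0)\neq 0$ for large $k$.
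\end{proof}

\section{The Shapovalov form near a truncation curve}\label{sec:form}

\subsection{Set-up}
A {\it box} is a point $b=(b_1,b_2,b_3)\in\bZ_{\geq 0}^3$, and boxes are ordered coordinatewise. Its {\it content} and {\it volume} are
$$x(b)=b_1x_1+b_2x_2+b_3x_3,\qquad v(b)=(b_1+1)(b_2+1)(b_3+1).$$
Its {\it wall} $\Gamma_b$ is the line $x(b)=1$. A {\it plane partition} $\pi$ is a finite, downward closed set of boxes. The smallest one containing $b$ is denoted by $[b]$, and it has size $v(b)$. Put
$$C_{\pi}(x)=\prod_{b\in\pi}(1-x(b)).$$
Given $y\in\cU$, we group the plane partitions of size $w$ into {\it clusters}. Two of them lie in the same cluster if they have the same multiset of contents at $y$.

Let $\cH$ be the Heisenberg algebra with $[J_m,J_n]=-m\sigma^{-1}\delta_{m+n,0}$ and $J_m^{\dagger}=J_{-m}$. Set $M=\cW(c,\lambda)\otimes\cH$. By MacMahon's formula, the rank of the weight space $M_w$ is the number of plane partitions of size $w$. We have an orthogonal decomposition
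\begin{equation}\label{eq:Mw}
M_w=\bigoplus_{v\leq w}\cW(c,\lambda)[v]\otimes\cH[w-v],
\end{equation}
and the form on $\cH$ is nondegenerate over $\cU$.

\begin{theorem}\label{thm:local}
Let $y\in\cU$, and let $\cO_y$ be the ring of holomorphic germs at $y$. Over $\cO_y$ there is an orthogonal decomposition $M_w=\bigoplus_{\cC}M_{\cC}$, indexed by the clusters at $y$, with the following properties.
\begin{enumerate}
\item $M_{\cC}$ has rank $|\cC|$, and its Gram determinant is a unit times $\prod_{\pi\in\cC}C_{\pi}$.
\item If $y\in\Gamma_b$ and every $\pi\in\cC$ contains $b$, the form on $M_{\cC}$ vanishes identically along $\Gamma_b$.
\end{enumerate}
\end{theorem}

The proof takes four steps.

\subsection{Step 1: the Yangian action}
Choose $\alpha$ with $\alpha^2=-\frac18\prod_i(1-2x_i)$, and let $\Delta$ be the weight operator of $M$. The modes $L_m$ and $W_m$ act on the first tensor factor. Define a self-adjoint operator on $M$ by
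\begin{equation}\label{eq:Omega}
\Omega=\alpha W_0-\sigma\sum_{m\in\bZ}J_{-m}L_m+\frac{\sigma^2}{6}(:\!JJJ\!:)_0+\frac{\sigma}{2}\sum_{m>0}mJ_{-m}J_m+\frac12\Delta .
\end{equation}
Set
$$e_0=J_{-1},\qquad f_0=-J_1,\qquad e_{j+1}=[\Omega,e_j],\qquad f_{j+1}=-[\Omega,f_j],\qquad \psi_j=[e_j,f_0].$$
Then $e_j^{\dagger}=-f_j$, and $e_1,-f_1$ are the modes of index $-1,1$ of the total conformal vector of $M$. Also $\psi_0=-\sigma^{-1}$ and $\psi_1=0$. Since $\Omega\one=e_1\one=0$, we have $\psi_j\one=0$ for $j\geq 1$.

Let
$$\varphi(u)=\prod_i\frac{u+x_i}{u-x_i},\qquad \log\varphi(u-z)=\sum_{r\geq 0}z^r\varphi_r(u).$$
The series $\varphi_r(u)$ begins with $(r+1)(r+2)\sigma u^{-r-3}$. So the equation
\begin{equation}\label{eq:P}
1+\sigma\sum_{j\geq0}\psi_ju^{-j-1}=\Big(1-\frac1u\Big)\exp\Big(\sum_{r\geq 0}P_r\varphi_r(u)\Big)
\end{equation}
defines operators $P_r$ as polynomials in the $\psi_j$, with $P_r\one=0$.

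\begin{theorem}[\cite{SV,MO}]\label{thm:SV}
Let $N\geq 3$ and let $x$ be a generic point of the line $x_3=1/N$. On $\cW^{\kappa}(\gsl_N)\otimes\cH$ we have $P_0=\Delta$, $P_1=\Omega$, and
\begin{equation}\label{eq:rel}
[P_r,P_s]=0,\qquad [P_r,e_j]=e_{j+r},\qquad [P_r,f_j]=-f_{j+r},\qquad [e_i,f_j]=\psi_{i+j}.
\end{equation}
\end{theorem}

We have used the variables of \cite{Ts,Pro}. In \cite{SV,MO} the relations are proved on Verma modules, so they hold on the vacuum module. There $P_1$ is the first Chern class of the tautological bundle, and it is expressed as a sum of zero modes of fields of weight at most $3$ and a multiple of $\sum_{m>0} mJ_{-m}J_m$. Formula \eqref{eq:Omega} is that operator written in the basis $J,L,W$. Its coefficients are fixed by four conditions: $\Omega\one=0$, the commutator $[\Omega,J_{-1}]$ is the translation operator, the characteristic polynomial in weight $2$ is $\prod_i(t-x_i)$, and $\mathrm{tr}\,\Omega^2=10\sum_ix_i^2$ in weight $3$. The sign of $\alpha$ is immaterial because of $\theta$.

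\begin{proposition}\label{prop:yang}
The relations \eqref{eq:rel}, with $P_0=\Delta$ and $P_1=\Omega$, hold on $M$ over all of $\cU$. The $P_r$ are self-adjoint. Over $\cO_y$, the module $M_w$ is spanned by the words $e_{j_1}\cdots e_{j_w}\one$.
\end{proposition}

\begin{proof}
On a fixed $M_w$, each relation is an identity between matrices with entries in $\bC[\cU][\alpha]$. It holds for both signs of $\alpha$ on the line $x_3=1/N$ whenever $N$ is large, because $M$ and $\cW^{\kappa}(\gsl_N)\otimes\cH$ agree in weights at most $N$. These lines are Zariski dense, so it holds everywhere. Next, $\psi_j^{\dagger}=[e_0,f_j]=\psi_j$, so the $P_r$ are self-adjoint.

By \eqref{eq:rel}, the span $M'$ of all words is stable under $e_j$, $f_j$, and $P_r$. Commutators of $e_0,e_1$ and of $f_0,f_1$ give all $J_m$ with $m\neq 0$. Hence $M'$ is stable under $X=\alpha W_0-\sigma\sum_m J_{-m}L_m$. For $m\neq 0$, the commutator $[X,J_m]$ is a unit times $L_m$. So $M'$ is stable under all $L_m$, then under $W_0$, and then under $[L_m,W_0]=2mW_m$. Since $J,L,W$ generate $M$, we get $M'=M$.
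\end{proof}

\subsection{Step 2: plane partitions}
In this step $x$ is generic. We recall the module of \cite{FJMM,Pro} in the form we need. Put
$$\chi_{\pi}(u)=\frac1u\prod_{b\in\pi}\varphi(u-x(b)),\qquad \psi_{\pi}(u)=(u-1)\chi_{\pi}(u).$$

\begin{lemma}\label{lem:poles}
The poles of $\chi_{\pi}$ are simple. They are the contents of the boxes that can be added to or removed from $\pi$, and these contents are distinct.
\end{lemma}

\begin{proof}
Let $I=\bZ_{\geq0}^3\setminus\pi$, with generating series $I(q_1,q_2,q_3)$. Contents correspond to the lines in $\bZ^3$ parallel to $(1,1,1)$. The generating function for the pole orders is $I(q)\prod_i(1-q_i)$, evaluated at $q_1q_2q_3=1$. On each line, only the lowest point $b\in I$ contributes. It contributes $1-r+s$, where $r$ counts the points $b-\epsilon_i$ in $I$, and $s\leq\binom r2$ counts the points $b-\epsilon_i-\epsilon_j$ in $I$ with $i<j$. This number is positive only if $r=0$ or $r=s=3$, and then it equals $1$. The first case says that $b$ is addable, and the second that $b-(1,1,1)$ is removable.
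\end{proof}

Fix a total order $\succ$ on boxes refining the partial order. For $b$ addable to $\pi$, set
$$a(\pi,b)=\prod_{b'\in\pi,\ b'\succ b}\varphi(x(b)-x(b')),\qquad r(\pi,b)=\sigma^{-1}\mathop{\mathrm{Res}}_{u=x(b)}\psi_{\pi}(u).$$
Each $b'$ in the product is incomparable with $b$, so every factor is finite and nonzero. On a vector space with basis $|\pi\rangle$, define
\begin{gather*}
P_r|\pi\rangle=\sum_{b\in\pi}x(b)^r|\pi\rangle,\qquad e_j|\pi\rangle=\sum_{b\ \text{addable}}x(b)^ja(\pi,b)|\pi+b\rangle,\\
f_j|\pi\rangle=-\sum_{b\ \text{removable}}x(b)^j\,\frac{r(\pi-b,b)}{a(\pi-b,b)}\,|\pi-b\rangle .
\end{gather*}
For distinct boxes $b,b'$ addable to $\pi$, write $\phi=\varphi(x(b')-x(b))$. Since $\varphi(u)\varphi(-u)=1$, we have
\begin{equation}\label{eq:square}
a(\pi,b)\,a(\pi+b,b')=\phi\; a(\pi,b')\,a(\pi+b',b),\qquad r(\pi+b,b')=\phi\; r(\pi,b').
\end{equation}
These identities show that $[e_i,f_j]$ is diagonal. By Lemma \ref{lem:poles} and $\varphi(0)=-1$, its eigenvalue on $|\pi\rangle$ is $\sigma^{-1}$ times the sum of the residues of $u^{i+j}\psi_{\pi}(u)$. So \eqref{eq:P} and \eqref{eq:rel} hold.

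Define a diagonal form by $\nu_{\emptyset}=1$ and $\nu_{\pi+b}=r(\pi,b)a(\pi,b)^{-2}\nu_{\pi}$, where $\nu_{\pi}$ is the norm of $|\pi\rangle$. It is well defined by \eqref{eq:square}, and it satisfies $e_j^{\dagger}=-f_j$. Moreover, $\nu_{\pi}/C_{\pi}$ is a ratio of products of nonzero homogeneous linear forms in $x$.

Fix $w$. There is a finite set of lines through the origin, which we call {\it resonance lines}, off which the following hold in sizes at most $w$: the functions $a(\pi,b)$ and $\nu_{\pi}/C_{\pi}$ are regular and nonzero, and distinct partitions have distinct multisets of contents.

\begin{proposition}\label{prop:generic}
At every point of $\cU$, the joint eigenvalues of the $P_r$ on $M_w$, counted with multiplicity, are $\sum_{b\in\pi}x(b)^r$ for $|\pi|=w$. If $y\in\cU$ is not on a resonance line, then $M_w$ has an orthogonal $\cO_y$-basis of eigenvectors $|\pi\rangle$, whose norms are units times $C_{\pi}$.
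\end{proposition}

\begin{proof}
The inner products of the words $e_{j_1}\cdots e_{j_w}\one$ are determined by \eqref{eq:P}, \eqref{eq:rel}, and $f_j\one=P_r\one=0$. So they agree in $M$ and in the module just constructed. Over the fraction field, the latter is spanned by words, its form is nondegenerate, and its weight $w$ space has the same dimension as $M_w$. Matching words therefore gives an isometry that commutes with the $P_r$. This proves the first statement generically, and it extends by continuity.

Off the resonance lines, the $P_r$ separate the $|\pi\rangle$ and the $a(\pi,b)$ are units. So the $\cO_y$-span of the words is $\bigoplus_{\pi}\cO_y|\pi\rangle$. By Proposition \ref{prop:yang}, this span is $M_w$.
\end{proof}

\subsection{Step 3: small parameters}
The next lemma shows that the resonance lines cause no degeneration.

\begin{lemma}\label{lem:origin}
If $x\in\cU$ and $|x_i|<\frac1{2w}$ for all $i$, the form on $M_w$ is nondegenerate.
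\end{lemma}

\begin{proof}
Otherwise, let $R$ be the lowest nonzero weight space of the radical of $\cW(c,\lambda)$. It has weight $v$ with $0<v\leq w$. It is killed by $L_m$ for $m>0$, and it is stable under $W_0$ and $\theta$. By \eqref{eq:Omega}, $\Omega$ acts on $R\otimes\one$ as $\alpha W_0+\frac v2$. Since $\theta W_0\theta=-W_0$, the trace of $W_0$ on $R$ is zero. So the eigenvalues of $\Omega$ on $R\otimes\one$ have average $\frac v2$. But by Proposition \ref{prop:generic}, each of them has absolute value at most $v^2\max_i|x_i|<\frac v2$.
\end{proof}

\subsection{Step 4: the local splitting}
\begin{proof}[Proof of Theorem \ref{thm:local}]
The generalized eigenspaces of $P_1,\dots,P_w$ at $y$ are indexed by the clusters. Their spectral projections extend holomorphically to a neighbourhood of $y$. This gives summands $M_{\cC}$ of rank $|\cC|$, which are orthogonal because the $P_r$ are self-adjoint. At a nearby point off the resonance lines, $M_{\cC}$ has the basis $\{|\pi\rangle\ |\ \pi\in\cC\}$. Such points are dense in $\Gamma_b$, which proves (2).

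For the same reason, the ratio of $\det M_{\cC}$ to $\prod_{\pi\in\cC}C_{\pi}$ has no zeros or poles off the resonance lines. The numerator does not vanish identically on a resonance line, by Lemma \ref{lem:origin}. Neither does the denominator, since it equals $1$ at the origin. So the ratio has trivial divisor, which proves (1).
\end{proof}

\begin{corollary}\label{cor:walls}
Fix $y\in\cU$ and $w$. Let $S$ be the set of boxes of volume at most $w$ and content $1$ at $y$.
\begin{enumerate}
\item If $S$ is empty, then $D_w(y)\neq 0$. If $S=\{b\}$ and $v(b)=w$, then near $y$, $D_w$ is a unit times $1-x(b)$.
\item If $y\in\Gamma_b$ and every box of $S$ is $\geq b$, the rank of $G_w$ is constant on $\Gamma_b$ near $y$.
\item Let $y$ be a real intersection point of distinct walls $\Gamma_b$ and $\Gamma_{b'}$, where $v(b')=w$ and $b'\not\geq b$. Assume that every box of $S$ other than $b'$ is $\geq b$, and that no partition in the cluster of $[b']$ contains $b$. Then on the real line $\Gamma_b$, the matrix $G_w$ fails to be nonnegative at all points close to $y$ on at least one side of $y$.
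\end{enumerate}
\end{corollary}

\begin{proof}
A partition of size at most $w$ contains only boxes of volume at most $w$. So (1) follows from Theorem \ref{thm:local}(1) and \eqref{eq:Mw}.

For (2) and (3), restrict to $\Gamma_b$, with a local coordinate $t$ at $y$. In a given cluster, either all partitions have a box of content $1$ at $y$, or none do. If none do, $M_{\cC}$ is unimodular. In case (2), every other cluster consists of partitions containing $b$, so its form is zero. Thus for $v\leq w$, each $M_v$ is a sum of a unimodular form and a zero form. Elementary divisors are additive in orthogonal sums, so by \eqref{eq:Mw} the same holds for $G_w$.

In case (3), the only change is in weight $w$, where $[b']$ forms a cluster by itself. The only box of $[b']$ with content $1$ at $y$ is $b'$, so $C_{[b']}$ has a simple zero at $t=0$. Hence $G_w$ has exactly one elementary divisor other than $0$ and $1$, namely $t$. If we diagonalize $G_w$ over the ring of real analytic germs, one diagonal entry changes sign at $t=0$.
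\end{proof}

\section{Families of unitary quotients}\label{sec:families}

\subsection{Principal $\cW$-algebras}
\begin{proposition}\label{prop:WN}
The points of family (1) are unitary.
\end{proposition}

\begin{proof}
By \eqref{eq:cN}, the points with $c>N-1$ have $x_3=1/N$ and $x_1x_2>0$. So $x_1$ and $x_2$ have negative real parts, and any box of content $1$ is $\geq(0,0,N)$. By Corollary \ref{cor:walls}(2), $G_w$ has its generic rank on the curve at all of these points. That rank is at most $\dim\cW^{\kappa}(\gsl_N)[w]$, and this bound is attained at $c=N-1$. So the rank is constant for $c\geq N-1$. Since $G_w$ is nonnegative at $c=N-1$, it is nonnegative throughout.
\end{proof}

\subsection{Grassmannian cosets}
Let $V=V^{\ell}(\gsl_{k+1})$ with $\ell$ real, and write $\gsl_{k+1}=\ga\oplus\gp$ with $\ga=\ggl_k$. Put $K=\mathrm U(k)$ and $\ga_-=t^{-1}\ga[t^{-1}]$. We give $V$ the Hermitian form attached to one of the real forms $\mathfrak{su}(k+1)$ or $\mathfrak{su}(k,1)$. Since the identification in Subsection \ref{sub:quot} is for generic levels, we need a lemma to specialize it.

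\begin{lemma}\label{lem:spec}
Suppose that $\ell\notin\{0,2,-k,-k-1,-2k,-\frac{2k+2}3\}$ and $c(\ell,k)>0$. If the form is nondegenerate on $V$ in weights at most $3$, and positive semidefinite on $\cG^{\ell}(k)$, then the point \eqref{eq:grass} is unitary.
\end{lemma}

\begin{proof}
As an $\widehat{\ga}$-module, $V$ is filtered by Weyl modules whose tops make up $\mathrm{Sym}(t^{-1}\gp[t^{-1}])$. In weights at most $2$, the tops with zero charge for the center of $\ga$ are the vacuum, and the trivial and adjoint modules in weight $2$. Consider the Sugawara operator $L_0^{\ga}$ on $V[3]^K$. Its eigenvalues on $Y=(\ga_-V)[3]^K$ are among $3$, $1$, and $1+\frac{k}{\ell+k}$, which are nonzero. It acts by zero on the $2$-dimensional quotient $V[3]^K/Y$.

Now $\cG^{\ell}(k)[3]$ is the orthogonal complement of $Y$, and it is killed by $L_0^{\ga}$. So it equals the kernel of $L_0^{\ga}$ and is complementary to $Y$. It is therefore nondegenerate, and it varies analytically with the level. The orthogonal complement of $\partial L$ in it is spanned by a primary vector of nonzero norm. Hence the normalized field $W$ is analytic in the level near $\ell$.

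By continuity from generic levels, the vacuum expectation values of words in the modes of $L$ and $W$ are those of $\cW(c,\lambda)$. As in Lemma \ref{lem:unit}, positivity forces $W_m^{\dagger}=W_{-m}$. So each $G_w$ is a Gram matrix of vectors in $\cG^{\ell}(k)$, and it is nonnegative.
\end{proof}

\subsection{The compact case}
\begin{proposition}
The points of families (2) and (5) are unitary.
\end{proposition}

\begin{proof}
For an integer $\ell\geq 3$, the compact form is positive semidefinite on $V$, and its radical begins in weight $\ell+1$. So Lemma \ref{lem:spec} gives family (2). Letting $\ell\to\infty$ gives family (5).
\end{proof}

\subsection{The noncompact case}
\begin{proposition}\label{prop:noghost}
The points of families (3) and (4) are unitary.
\end{proposition}

\begin{proof}
Write $\ell=-n-2k$. Then $n>0$, and $n$ is an integer if $k\geq 2$. We use the real form $\mathfrak{su}(k,1)$, for which the currents in $\ga$ have negative norm and those in $\gp$ have positive norm. At any level below $-k-1$ the form on $V$ is nondegenerate, since the Sugawara weight of a singular vector would be nonpositive. By Lemma \ref{lem:spec}, it suffices to prove that the form is semidefinite on $\cG^{\ell}(k)$. We follow \cite{FGZ}.

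For a graded Hermitian $K$-module with maximal positive and negative submodules $U^{\pm}$, let $\mathrm{sig}=\mathrm{ch}\,U^+-\mathrm{ch}\,U^-$. For $g\in K$, put
$$A_{\pm}=\prod_{m\geq1}\det\nolimits_{\ga}(1\pm q^mg),\qquad B=\prod_{m\geq1}\det\nolimits_{\gp}(1-q^mg).$$
The signature of $V$ is constant for levels below $-k-1$. Letting the level tend to $-\infty$, where $V$ becomes a Fock space, gives
$$\mathrm{ch}\,V=\frac1{A_-B},\qquad \mathrm{sig}\,V=\frac1{A_+B}.$$

Let $E$ be the simple vacuum $\widehat{\ga}$-module of level $n$ on $\gsl_k$ and of level $-\ell$ on the center. It is positive definite. The total level of $V\otimes E$ is $-2k$ on $\gsl_k$ and $0$ on the center, so we may form the relative BRST complex
$$\mathsf C=(V\otimes E\otimes\Lambda)^K.$$
Here $\Lambda$ is the exterior algebra on the ghost modes $\mathsf b_{-m},\mathsf c_{-m}$ for $m\geq1$. Give it the form with $\mathsf b_m^{\dagger}=\mathsf b_{-m}$ and $\mathsf c_m^{\dagger}=\mathsf c_{-m}$, for ghosts indexed by a Hermitian basis of $\ga$. The differential $d$ is self-adjoint, and the form pairs ghost degrees $i$ and $-i$ perfectly. The supercharacter of $\Lambda$ is $A_-^2$. The form is hyperbolic on the generators, so $\mathrm{sig}\,\Lambda=A_+A_-$.

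The complex is finite-dimensional in each weight, and it is bigraded by the numbers of $\mathsf b$'s and $\mathsf c$'s. The part of $d$ that removes a $\mathsf b$ computes the homology of $\ga_-$ with coefficients in $V\otimes E\otimes\Lambda(\mathsf c)$. This module is free over $U(\ga_-)$, because $V$ is. Hence $H^i(\mathsf C)=0$ for $i<0$, and by duality also for $i>0$. Since $\mathrm{im}\,d=(\ker d)^{\perp}$, passing to cohomology preserves the signature. Therefore
$$\mathrm{sig}\,H^0=\int_K\frac{\mathrm{ch}\,E\cdot A_+A_-}{A_+B}\,dg=\int_K\frac{\mathrm{ch}\,E\cdot A_-^2}{A_-B}\,dg=\mathrm{ch}\,H^0,$$
and $H^0$ is positive definite. Finally, $v\mapsto v\otimes\one\otimes 1$ sends $\cG^{\ell}(k)$ to cocycles of degree $0$ and preserves inner products.
\end{proof}

\section{Completeness of the list}\label{sec:complete}

\subsection{Set-up}
By Lemma \ref{lem:unit}, we may assume that $c>0$ and that $\lambda$ is real. The exceptional curves are treated in Subsection \ref{sub:exc}. Off them, the $x_i$ are either real or include a conjugate pair. After permuting them, the condition $c=\sigma^{-1}\prod_i(1-x_i)>0$ leaves four cases.
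\begin{enumerate}
\item[(I)] $0<x_3<\frac12$, and $x_1,x_2$ are both negative or are complex conjugate.
\item[(II)] $x_1<0<x_2<1<x_3$.
\item[(III)] $\frac12<x_3<1$ and $x_1\leq x_2<0$.
\item[(IV)] $\frac12<x_3<1$, and $x_1=\bar x_2$ is not real.
\end{enumerate}

\subsection{Case I}
\begin{proposition}\label{prop:I}
In Case I, if $\mu_3$ is an integer, the point lies in family (1). Otherwise $D_w<0$ for $w=\lceil\mu_3\rceil+1$.
\end{proposition}

\begin{proof}
The first claim follows from \eqref{eq:cN}. For the second, let $N'=\lceil\mu_3\rceil$ and choose an integer $N\geq w$. Follow the path $tx$ for $\mu_3/N\leq t\leq 1$, along which $c$ and $\lambda$ are real. A box of volume at most $w$ other than $(0,0,N')$ has $b_3<N'$, so its content has real part less than $1$. By Corollary \ref{cor:walls}(1), $D_w$ has a single zero on the path, at $t=\mu_3/N'$, and this zero is simple. The path starts in family (1), where $D_w>0$. So $D_w<0$ at its end.
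\end{proof}

\subsection{Cases II and III}
We introduce real coordinates $(m,k)$ and put $p=m+k$. In both cases $k>0$.
$$
\begin{array}{|c|c|c|c|c|c|}
\hline
\text{Case} & x & \text{Range} & \ell & A_m & v_A(m)\\ \hline
\text{II} & \frac1m(-p-1,\,1,\,p) & m>2 & m & (0,m,0) & m+1\\ \hline
\text{III} & \frac1{m+2k}(1-p,\,-1,\,p) & m>0,\ p\geq 2 & -m-2k & (0,m,2) & 3(m+1)\\ \hline
\end{array}
$$
With $\ell$ as listed, these are the points \eqref{eq:xgrass}. In Case II we have omitted $1<m<2$. There $c<m-1<1$, so Lemma \ref{lem:small} applies. We also set
$$B_k=(k,0,k+1),\qquad v_B(k)=(k+1)(k+2).$$
When $m$ is an integer, the line with that value of $m$ is the wall of the box $A_m$, whose volume is $v_A(m)$. The same holds for $k$ and $B_k$.

The points with $m,k\in\bZ$ are those of families (2) and (3). In Case III, the points with $k=1$ lie in family (4). So do those with $m=1$, because exchanging $x_1$ and $x_2$ sends $(1,k)$ to $(1/k,1)$. We must exclude all the others.

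\begin{lemma}\label{lem:boxes}
A box $b$ of content $1$ at $(m,k)$ satisfies one of the following.
\begin{enumerate}
\item[(a)] $b\geq A_m$, and either $m\in\bZ$ and $b\in A_m+\bZ_{\geq0}(1,1,1)$, or $v(b)>v_A(m+1)$.
\item[(b)] $b\geq B_k$, and either $k\in\bZ$ and $b\in B_k+\bZ_{\geq0}(1,1,1)$, or $v(b)>v_B(k+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d=b_3-b_1$. In Case II, the condition $x(b)=1$ reads $b_2-b_1=m-dp$. The values $d=0$ and $d=1$ give translates of $A_m$ and $B_k$. If $d\leq-1$, then $b_2>2m$, so $v(b)>m+2$. If $d\geq2$, then $b_3>b_1\geq k+p>k+2$, so $v(b)>(k+3)^2$.

In Case III, the condition reads $b_2-b_1=m+(d-2)p$. The values $d=2$ and $d=1$ give translates of $A_m$ and $B_k$. If $d\geq3$, then $b_2\geq m+2$ and $b_3\geq 3$, so $v(b)\geq4(m+3)$. If $d\leq0$, then $b_1\geq k+(1-d)p$. So $b_1$ and $b_3=b_1+d$ are both at least $k+2$, and $v(b)\geq(k+3)^2$.
\end{proof}

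\begin{lemma}\label{lem:clusters}
Let $m$ and $k$ be integers, and consider the clusters at $(m,k)$.
\begin{enumerate}
\item No partition in the cluster of $[A_m]$ contains $B_k$, provided that $k\geq2$ in Case III.
\item No partition in the cluster of $[B_k]$ contains $A_m$, provided that $m\geq2$ in Case III.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale the contents to be integers, by dropping the prefactor of $x$ in the table.

A partition containing $B_k$ contains $(k,0,0)$. In Case II this box has negative content, while the contents of $[A_m]$ are nonnegative. In Case III its content is $-k(p-1)<-m$, while those of $[A_m]$ are at least $-m$. This proves (1).

A partition containing $A_m$ contains $(0,1,0)$. In Case II this box has content $1$, while the contents of $[B_k]$ are congruent modulo $p$ to one of $0,-1,\dots,-k$. In Case III it has content $-1$, while those of $[B_k]$ are congruent to one of $0,1,\dots,k$. A match would require $p\leq k+1$, which is false since $m\geq2$.
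\end{proof}

\begin{proposition}\label{prop:lattice}
Let $(m_0,k_0)\notin\bZ^2$ be a point of Case II or III. In Case III, assume that $m_0\neq1$ and $k_0\neq1$. Put $m'=\lceil m_0\rceil$ and $k'=\lceil k_0\rceil$. One of the following holds.
\begin{enumerate}
\item $m_0\notin\bZ$, and either $k_0\in\bZ$ or $v_A(m')\leq v_B(k')$. Then $G_w$ is not nonnegative for $w=v_A(m')$.
\item $k_0\notin\bZ$, and either $m_0\in\bZ$ or $v_B(k')<v_A(m')$. Then $G_w$ is not nonnegative for $w=v_B(k')$.
\end{enumerate}
\end{proposition}

\begin{proof}
The two hypotheses clearly cover all possibilities. Assume (1). In Case III we have $k'\geq2$. Indeed, $k'=1$ would give $k_0<1$ and $m_0>1$, and then $v_A(m')\geq9>6=v_B(k')$.

Move along the wall $k=k'$ with $m\geq m_0$. By Lemma \ref{lem:boxes}, every box of content $1$ and volume at most $w$ is $\geq B_{k'}$, except for the box $A_{m'}$ at the point $m=m'$. By Corollary \ref{cor:walls}(2), the signature of $G_w$ is constant for $m>m'$, and also for $m_0\leq m<m'$. The first interval contains integer points, so $G_w$ is nonnegative on it by Section \ref{sec:families}. By Lemma \ref{lem:clusters}(1), we may apply Corollary \ref{cor:walls}(3) at $(m',k')$ with $b=B_{k'}$ and $b'=A_{m'}$. It follows that $G_w$ has a negative eigenvalue at $(m_0,k')$.

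If $k_0\in\bZ$, we are done. Otherwise, consider the segment $m=m_0$, $k_0\leq k<k'$. By Lemma \ref{lem:boxes}, a box of content $1$ on it has volume greater than $v_A(m')$ or greater than $v_B(k')$, hence greater than $w$. So $G_w$ is nondegenerate on the segment. It has a negative eigenvalue for $k$ close to $k'$, and therefore also at $k_0$.

Now assume (2). In Case III we have $m'\geq2$, since $m'=1$ would give $m_0<1$ and $k_0>1$, and then $v_B(k')\geq12>6=v_A(m')$. We repeat the argument with the roles of the two coordinates exchanged. That is, we move along the wall $m=m'$, use Lemma \ref{lem:clusters}(2) at $(m',k')$, and, if $m_0\notin\bZ$, finish along the segment $k=k_0$, $m_0\leq m<m'$.
\end{proof}

\subsection{Case IV}
\begin{proposition}\label{prop:IV}
No point of Case IV is unitary.
\end{proposition}

\begin{proof}
A box with real content has $b_1=b_2$. Its content is then an integer multiple of $x_3$, so it is not $1$. Thus every $G_w$ is nondegenerate. The image of this region in the $(c,\lambda)$-plane is connected, so the signatures are constant on it. As $|\mathrm{Im}\,x_1|\to\infty$, we have $c\to\mu_3-1\in(0,1)$. So the region contains points that are not unitary by Lemma \ref{lem:small}, and hence none of its points are unitary.
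\end{proof}

\subsection{The exceptional curves}\label{sub:exc}
We use the following consequence of the fact that the zero set of a holomorphic function of two variables is a curve. If the function has no zeros off a line, and does not vanish identically on that line, then it has no zeros.

\begin{proposition}\label{prop:exc}
A unitary point with $c\neq 0$ on an exceptional curve belongs to family (1) or (5).
\end{proposition}

\begin{proof}
First consider $(2k_0,0)$ with $k_0>0$ not an integer, and let $w=v_B(\lceil k_0\rceil)$. Put $t=1/\ell$ in \eqref{eq:grass}. Then $c$ and $\lambda$ are holomorphic in $(t,k)$ near $(0,k_0)$, and they equal $(2k,0)$ at $t=0$. With $d=b_3-b_1$, we have
$$x(b)=d+t(dk+b_2-b_1).$$
For a box of volume at most $w$ and small $t\neq0$, this equals $1$ only if $d=1$ and $k\in\bZ$. So $D_w\neq0$ near $(0,k_0)$ when $t\neq0$. By Lemma \ref{lem:exc}, $D_w\neq 0$ also at $t=0$. For small $t>0$, Proposition \ref{prop:lattice}(2) shows that $G_w$ has a negative eigenvalue. Hence it has one at $t=0$.

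Next consider the triple $(0,0,s_0)$, where $c=s_0-1$. By Lemma \ref{lem:small} we may assume that $s_0>2$. If $s_0$ is an integer, the point is in family (1). Otherwise let $w=\lceil s_0\rceil+1$, and deform the triple by
$$\mu_3=s,\qquad \mu_1\mu_2=r,\qquad \mu_1+\mu_2=-r/s.$$
As $r\to0$ we have $|x_1|\to\infty$, and $x(b)=(b_1-b_2)x_1+(b_3-b_2)/s$. So for small $r\neq0$ and $s$ close to $s_0$, no box of volume at most $w$ has content $1$. As before, $D_w\neq0$ at $(r,s)=(0,s_0)$. For small $r>0$ we are in Case I, where $D_w<0$ by Proposition \ref{prop:I}. So $D_w<0$ at $r=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The five families are unitary by Section \ref{sec:families}. All other points are excluded by Lemmas \ref{lem:unit} and \ref{lem:small}, together with Propositions \ref{prop:I}--\ref{prop:exc}.
\end{proof}

\begin{corollary}\label{cor:final}
\
\begin{enumerate}
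\item There is no point $(c,\lambda)$ at which $\cW(c,\lambda)$ itself is unitary.
\item For each $\mu\in(1,2)$, there is a sequence of unitary points along which $c\to\infty$ and one of the $\mu_i$ tends to $\mu$. All but finitely many terms of any such sequence lie in family (3).
\end{enumerate}
\end{corollary}

\begin{proof}
Each of the five families lies in the closure of a wall of a box $(0,0,N)$ or $B_k$. By Theorem \ref{thm:local}, some $D_w$ vanishes there. Also $D_2=0$ when $c=0$. This proves (1).

In family (3) we have $\mu_3=\ell/(\ell+k)$. Letting $k\to\infty$ with $\mu_3\to\mu$ gives $c\to\infty$. In families (1) and (2), no $\mu_i$ has real part in $(1,2)$, and in family (5) we have $\lambda=0$, so the $\mu_i$ are not defined. In family (4), $c\to\infty$ forces $\ell\to-2$, and then the only positive $\mu_i$ tends to $2$. This proves (2).
\end{proof}

\begin{thebibliography}{CKLW}

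\bibitem[ACL]{ACL} T. Arakawa, T. Creutzig, and A. Linshaw, \textit{$W$-algebras as coset vertex algebras}, Invent. Math. 218 (2019).

\bibitem[BH]{BH} J. Bj\"ornsson and S. Hwang, \textit{On the unitarity of gauged non-compact WZNW strings}, Nuclear Phys. B 797 (2008).

\bibitem[BK]{BK} I. Bakas and E. Kiritsis, \textit{Beyond the large $N$ limit: non-linear $W_{\infty}$ as symmetry of the $SL(2,R)/U(1)$ coset model}, Internat. J. Modern Phys. A 7, Suppl. 1A (1992).

\bibitem[CKL]{CKL} T. Creutzig, V. Kovalchuk, and A. Linshaw, \textit{Building blocks for $\cW$-algebras of classical types}, arXiv preprint (2024).

\bibitem[CKLW]{CKLW} S. Carpi, Y. Kawahigashi, R. Longo, and M. Weiner, \textit{From vertex operator algebras to conformal nets and back}, Mem. Amer. Math. Soc. 254 (2018).

\bibitem[CL]{CL} T. Creutzig and A. Linshaw, \textit{Trialities of $\cW$-algebras}, Camb. J. Math. 10 (2022).

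\bibitem[CTW]{CTW} S. Carpi, Y. Tanimoto, and M. Weiner, \textit{Unitary representations of the $\cW_3$-algebra with $c\geq2$}, Transform. Groups 28 (2023).

\bibitem[DL1]{DL1} C. Dong and X. Lin, \textit{Unitary vertex operator algebras}, J. Algebra 397 (2014).

\bibitem[DL2]{DL2} C. Dong and X. Lin, \textit{The extensions of $L_{sl_2}(k,0)$ and preunitary vertex operator algebras with central charges $c<1$}, Comm. Math. Phys. 340 (2015).

\bibitem[DPL]{DPL} L. Dixon, M. Peskin, and J. Lykken, \textit{$N=2$ superconformal symmetry and $SO(2,1)$ current algebra}, Nuclear Phys. B 325 (1989).

\bibitem[FGZ]{FGZ} I. Frenkel, H. Garland, and G. Zuckerman, \textit{Semi-infinite cohomology and string theory}, Proc. Natl. Acad. Sci. USA 83 (1986).

\bibitem[FJMM]{FJMM} B. Feigin, M. Jimbo, T. Miwa, and E. Mukhin, \textit{Quantum toroidal $\ggl_1$-algebra: plane partitions}, Kyoto J. Math. 52 (2012).

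\bibitem[FKRW]{FKRW} E. Frenkel, V. Kac, A. Radul, and W. Wang, \textit{$\cW_{1+\infty}$ and $\cW(\ggl_N)$ with central charge $N$}, Comm. Math. Phys. 170 (1995).

\bibitem[FQS]{FQS} D. Friedan, Z. Qiu, and S. Shenker, \textit{Details of the non-unitarity proof for highest weight representations of the Virasoro algebra}, Comm. Math. Phys. 107 (1986).

\bibitem[GG]{GG} M. Gaberdiel and R. Gopakumar, \textit{Triality in minimal model holography}, J. High Energy Phys. 07 (2012) 127.

\bibitem[GKO]{GKO} P. Goddard, A. Kent, and D. Olive, \textit{Unitary representations of the Virasoro and super-Virasoro algebras}, Comm. Math. Phys. 103 (1986).

\bibitem[GR]{GR} D. Gaiotto and M. Rap\v{c}\'ak, \textit{Vertex algebras at the corner}, J. High Energy Phys. 01 (2019) 160.

\bibitem[KL]{KL} V. Kac and J. Liberati, \textit{Unitary quasi-finite representations of $W_{\infty}$}, Lett. Math. Phys. 53 (2000).

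\bibitem[KMP]{KMP} V. Kac, P. M\"oseneder Frajria, and P. Papi, \textit{On unitary vertex operator algebras}, arXiv:2610.29878.

\bibitem[La]{La} R. Langlands, \textit{On unitary representations of the Virasoro algebra}, in Infinite-dimensional Lie algebras and their applications, World Scientific, 1988.

\bibitem[Li]{Li} H. Li, \textit{Symmetric invariant bilinear forms on vertex operator algebras}, J. Pure Appl. Algebra 96 (1994).

\bibitem[Lin]{Lin} A. Linshaw, \textit{Universal two-parameter $\cW_{\infty}$-algebra and vertex algebras of type $\cW(2,3,\dots,N)$}, Compos. Math. 157 (2021).

\bibitem[MO]{MO} D. Maulik and A. Okounkov, \textit{Quantum groups and quantum cohomology}, Ast\'erisque 408 (2019).

\bibitem[PR]{PR} T. Proch\'azka and M. Rap\v{c}\'ak, \textit{Webs of $\cW$-algebras}, J. High Energy Phys. 11 (2018) 109.

\bibitem[Pro]{Pro} T. Proch\'azka, \textit{$\cW$-symmetry, topological vertex and affine Yangian}, J. High Energy Phys. 10 (2016) 077.

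\bibitem[SV]{SV} O. Schiffmann and E. Vasserot, \textit{Cherednik algebras, $W$-algebras and the equivariant cohomology of the moduli space of instantons on $\mathbb A^2$}, Publ. Math. Inst. Hautes \'Etudes Sci. 118 (2013).

\bibitem[Ts]{Ts} A. Tsymbaliuk, \textit{The affine Yangian of $\ggl_1$ revisited}, Adv. Math. 304 (2017).

\end{thebibliography}

\end{document}
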